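\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Cx}{\mathbf C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Uc}{\mathcal U}

\title[Local reflexivity]{Local reflexivity of free products and tensor products of C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Local reflexivity of separable C$^*$-algebras is shown to pass to inductive limits and to reduced amalgamated free products, but not to spatial tensor products. In fact, there is a finitely generated group $G$ such that $C^*_r(G)$ is simple and locally reflexive, while $C^*_r(G)\otimes C^*_r(G)$ is not locally reflexive.
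\end{abstract}

\maketitle

\section*{Introduction}

A unital C$^*$-algebra $A$ is called \emph{locally reflexive} if, for every finite dimensional operator system $E\subseteq A^{**}$, the inclusion of $E$ is a point-weak$^*$ limit of completely positive contractions $E\to A$. A nonunital algebra is locally reflexive if its unitization is. The notion is due to Effros and Haagerup \cite{EH}, who were building on work of Archbold and Batty \cite{AB}. It passes to subalgebras, quotients and split extensions, and it fails for the full C$^*$-algebra of a nonabelian free group. Chapter 9 of \cite{BO} contains an account of the theory.

Kirchberg proved that exact C$^*$-algebras are locally reflexive \cite{K1} and asked about the converse \cite{K2}. Sako \cite{Sa} obtained the converse for uniform Roe algebras. P.~Dong and Z.~Dong \cite{DD} showed that $C^*_r(K\wr H)$ is not locally reflexive when $K$ is nontrivial and $H$ is not exact. Very recently, Zhao and Z.~Dong \cite{ZD} answered Kirchberg's question by finding a reduced group C$^*$-algebra that is locally reflexive and not exact.

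Exactness is preserved by inductive limits, by spatial tensor products and, as Dykema proved \cite{Dy}, by reduced amalgamated free products. A positive answer to Kirchberg's question would have given the same three permanence properties for local reflexivity. The negative answer decides none of them, and to my knowledge all three have remained open. The difficulty is that the bidual of the resulting algebra is not obtained by applying the same construction to the biduals of the pieces.

Here the three questions are settled for separable C$^*$-algebras. The main result is that \emph{the spatial tensor product of two locally reflexive C$^*$-algebras need not be locally reflexive}, even when both are the same simple reduced group C$^*$-algebra (Theorem \ref{tensor} and Corollary \ref{square}). In the other direction, local reflexivity is preserved by inductive limits (Theorem \ref{limit}) and by reduced amalgamated free products (Theorem \ref{free}). It is also preserved by tensor products in which one factor is exact. So the main result contains the existence of a nonexact locally reflexive algebra. That existence theorem belongs to \cite{ZD}; we do not use it, because we need groups with additional structure.

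The starting point is the argument of \cite{Dy}. There, a long reduced word is cut at a position that is spread out over many syllables. The resulting maps approximately factor the free product through algebras assembled by split extensions, and exactness is inherited from these. We prove a corresponding inheritance lemma for local reflexivity, which leads to the free product theorem. We also carry the averaged cut over to small cancellation groups, where relators play the part of syllables. It shows that representations living away from the large relators generate injective von Neumann algebras, so that local reflexivity can be tested on the relators themselves.

Our relators are coverings, of degree $n^{2/5}$, of random graphs with $n$ vertices. Each gives $n$ finite subgroups of order $n^{2/5}$, which turn out to be too small to harm local reflexivity. In a product of three such groups, the corresponding subgroups have order $n^{6/5}$. Their $n$ averaging projections then have small total trace, and this is incompatible with local reflexivity.

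Several tools are borrowed. Random labellings of graphs of large girth come from Gromov \cite{Gr} and Osajda \cite{Os}, and coverings were used as relators in \cite{AO,Os}. Lemma \ref{cut} is a form of the relative property A of \cite{DG}. The treatment of random signings follows \cite{BL,Tr}, and the use of concentration uniformly over matrix coefficients of moderate size is in the spirit of \cite{Pi}. Other debts are recorded where they occur.

In \S1, three groups are constructed. In \S2, some lemmas about their Cayley graphs are proved. The positive permanence results are in \S3, which is independent of the first two sections. In \S4, the three group C$^*$-algebras are shown to be locally reflexive, and in \S5 their tensor product is shown not to be.

\section{The construction of three groups}

Throughout the paper we fix
$$d=1000,\qquad q=(3d)^{2000},\qquad S=\{1,\dots,d\}\times\{1,\dots,q\},$$
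and for positive integers $j$ and $n$ we put
$$\alpha_j=(5d)^{-1}(15d\cdot4^{j+1})^{-j},\qquad \ell(n)=\lfloor\tfrac1{200}\log_{3d}n\rfloor .$$
If $\ell(n)\ge1$, then $n\le(3d)^{400\ell(n)}$. The first lemma is a version of Erd\H os's deletion argument.

\begin{lemma}\label{graphs}
For every large even $n$ there is a bipartite graph $\Omega_n$ with $n$ vertices, whose edge set is a disjoint union of $d$ matchings, with the following properties. Its average degree is at least $0.99d$, its girth is at least $100\ell(n)$, and for every $j\ge1$,
\begin{equation}\label{sparse}
\text{every set $U$ of at most $\alpha_jn$ vertices spans at most $(1+1/j)|U|$ edges.}
\end{equation}
\end{lemma}

\begin{proof}
Take $d$ independent uniform perfect matchings between two sets of size $n/2$. Any $k$ prescribed edges, in prescribed matchings, are all present with probability at most $(6/n)^k$. Let $1\le s\le\alpha_jn$ and $k=\lceil(1+1/j)s\rceil$. A set of $s$ vertices carries at most $ds^2/4$ potential edges. Hence the expected number of such sets spanning at least $k$ edges is at most
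$$\Big(\frac{3n}s\Big)^s\Big(\frac{3ds^2}{4k}\cdot\frac6n\Big)^k\le\Big(15d\,(5ds/n)^{1/j}\Big)^s\le4^{-(j+1)s}.$$
The sum over all $j$ and $s$ is less than $1/10$. The expected number of cycles of length $k$ is at most $(3d)^k$. So with probability at least $1/2$ there are at most $2\sqrt n$ cycles of length less than $100\ell(n)$. Choose an outcome with both properties and delete an edge from each of these cycles.
\end{proof}

\begin{para}\label{labelled}
A \emph{labelled graph} has oriented edges, each labelled by an element of $S$. A path then carries a word in $S^{\pm1}$. It is \emph{reduced} if it does not backtrack. In all our graphs, a word $w$ labels at most one path starting at a given vertex $x$. If there is such a path, its endpoint is denoted $xw$.

Let $\Theta$ be a labelled graph whose vertex set $V$ has $n$ elements. A \emph{signing} $\sigma$ assigns $\pm1$ to each edge, and is extended multiplicatively to paths. Define a contraction $T^\sigma_w$ on $\ell^2(V)$ by
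$$(T_w^\sigma f)(x)=\begin{cases}\sigma(p)f(xw)&\text{if $w$ labels a path $p$ starting at $x$,}\\0&\text{otherwise.}\end{cases}$$
Thus $\sum_{s\in S^{\pm1}}T_s^\sigma$ is the signed adjacency operator. A function $f$ from $V$ to a Hilbert space is \emph{flat} if $\|f(x)\|^2\le1/n$ for all $x$. Let $\mathcal B(t,r)$ be the set of families $b=(b_w)$ of contractions in $M_r(\Cx)$, indexed by the reduced words of length at most $t$, including the empty word. For $b\in\mathcal B(t,r)$ put
$$F(\Theta,\sigma;b)=\max\Big\{\operatorname{Re}\sum_w\langle(T_w^\sigma\otimes b_w)f,f\rangle\ \Big|\ f:V\to\Cx^r\text{ is flat}\Big\}.$$
\end{para}

\begin{lemma}\label{data}
For $t=1,2,\dots$ one can choose a power $n_t$ of $32$, labelled graphs $\Theta_t$ and $\Theta_t'$ whose underlying graphs are spanning subgraphs of $\Omega_{n_t}$, a signing $\sigma_t'$ of $\Theta_t'$, and a map $c_t$ from the edges of $\Theta_t$ to $K_t^3$, where $K_t$ is the elementary abelian $2$-group of order $n_t^{2/5}$, so that the following hold with $\ell_t=\ell(n_t)$.
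\begin{enumerate}
\item[(i)] $\ell_1\ge1$ and $\ell_{t+1}\ge4^{3n_t^8}$.
\item[(ii)] The label of a reduced path of length $\ell_t$ in $\Theta_t\sqcup\Theta_t'$ labels no other path in $\bigsqcup_{u\ge t}(\Theta_u\sqcup\Theta_u')$.
\item[(iii)] In $\Theta_t\sqcup\Theta_t'$ there are at most $n_t^2$ ordered pairs of distinct reduced paths of positive length with the same label.
\item[(iv)] The average degree of $\Theta_t$ is at least $0.95d$.
\item[(v)] For every nontrivial character $\chi$ of $K_t^3$, the adjacency operator of $\Theta_t$ with signing $\chi\circ c_t$ has norm at most $7d/8$.
\item[(vi)] For every character $\chi$ of $K_t^3$ and every $b\in\mathcal B(t,|K_t|)$,
$$F(\Theta_t,\chi\circ c_t;b)\le F(\Theta_t',\sigma;b)+1/t,$$
where $\sigma=1$ if $\chi$ is trivial and $\sigma=\sigma_t'$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the choices have been made for all $u<t$. Let $W_u$ be the set of labels of reduced paths of length $\ell_u$ in $\Theta_u\sqcup\Theta'_u$, so that $|W_u|\le2n_ud^{\ell_u}$. Let $n=n_t$ be large, in particular large enough for (i), and write $\ell=\ell(n)$.

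Take two copies of $\Omega_n$, with all edges oriented from one side to the other. Label each edge by $(i,a)$, where its \emph{index} $i$ names the matching containing it and its \emph{colour} $a$ is chosen uniformly at random. Give each edge of the first copy a uniform element of $K_t^3$, and each edge of the second a uniform sign. All choices are independent. Now delete, simultaneously, every edge lying on a path with label in $\bigcup_{u<t}W_u$. This defines $\Theta_t$, $\Theta_t'$, $c_t$ and $\sigma_t'$. The deletion takes care of the part of (ii) that compares different stages.

Consider two distinct reduced paths of length $k\le\ell$, before the deletion, with the same sequence of indices and orientations. There are at most $4n^2d^k$ such pairs. The two paths cannot have the same edge in the same position, since they would then coincide. Equality of their colours therefore identifies at least $k$ independent variables in classes of size at least two, and has probability at most $q^{-k/2}$. As $4n^2(d/\sqrt q)^\ell\to0$, the rest of (ii) holds with probability tending to $1$. The expected number of pairs with equal labels and $1\le k\le\ell$ is less than $n^2/10$. So (iii) fails with probability at most $1/10+o(1)$.

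A given edge is deleted with probability at most $\sum_{u<t}\ell_u|W_u|q^{-\ell_u}<10^{-3}$. So with probability at least $9/10$, at most one percent of the edges of the first copy are deleted, and (iv) holds.

For (v), fix the colours and a nontrivial $\chi$. The signs $\chi\circ c_t$ are independent and uniform. Let $T$ be the signed adjacency operator. We claim that
\begin{equation}\label{discrete}
\langle Tu,u\rangle\le\tfrac d2\|u\|^2\qquad\text{for all }u\in\{0,\pm1\}^V,
\end{equation}
except with probability exponentially small in $n$. Let $s=\|u\|^2$. If $s\le\alpha_1n$, then \eqref{sparse} gives $\langle Tu,u\rangle\le4s$. If $s>\alpha_1n$, there are at most $(6/\alpha_1)^s=(7200d^2)^s$ choices of $u$. For each of them $\langle Tu,u\rangle/2$ is a sum of at most $ds/2$ independent signs, so Hoeffding's inequality bounds the probability of failure by $\exp(-ds/16)$. Since $7200d^2\exp(-d/16)<1/2$, the claim follows. There are only $n^{6/5}$ characters, so with probability tending to $1$ it holds for all nontrivial $\chi$.

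Assume \eqref{discrete} and let $v$ be a real unit vector. For an edge $e=xy$, let $a_e\ge b_e$ be the numbers $|v(x)|$ and $|v(y)|$, and let $\epsilon_e$ be the sign of $\chi(c_t(e))v(x)v(y)$. Apply \eqref{discrete} to $u=\operatorname{sgn}(v)1_{\{v^2>\theta\}}$ and integrate over $\theta>0$. This gives $2\sum_e\epsilon_eb_e^2\le d/2$. We also have $\sum_e(a_e^2+b_e^2)\le d$ and
$$2\epsilon_ea_eb_e\le\tfrac32\epsilon_eb_e^2+\tfrac12(a_e^2+b_e^2).$$
Summing over $e$ yields $\langle Tv,v\rangle\le7d/8$. The graph is bipartite, so the spectrum of $T$ is symmetric, and (v) follows.

In the proof of (vi), constants may depend on $t$ and on the earlier stages, but not on $n$. For fixed $\chi$ and $b$, the two values of $F$ in (vi) are random variables with the same distribution. Changing the random data on one edge changes the presence, label or sign of only $O(1)$ edges. It therefore affects $O(1)$ paths of length at most $t$, and by flatness it changes $F$ by $O(1/n)$. By the bounded differences inequality \cite{Mc}, each of the two variables is within $1/(4t)$ of their common mean, except with probability $2\exp(-\kappa n)$ for a constant $\kappa>0$. Moreover, $F$ is $1$-Lipschitz in $b$ for the norm $\sum_w\|b_w\|$, and $\mathcal B(t,n^{2/5})$ has a $1/(4t)$-net of size $\exp(O(n^{4/5}))$. A union bound over the net and the characters shows that (vi) holds with probability tending to $1$.

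Thus, for large $n$, all the requirements hold with positive probability.
\end{proof}

\begin{para}\label{groups}
Write $c_t=(c_t^1,c_t^2,c_t^3)$ and fix $j\in\{1,2,3\}$. By a \emph{base of level $t$} we mean one of the two triples
$$(\Theta,K,c)=(\Theta_t,K_t,c_t^j)\qquad\text{or}\qquad(\Theta,K,c)=(\Theta_t',\{\pm1\},\sigma_t').$$
Its \emph{cover} has vertex set $V\times K$. Each edge $e$ from $x$ to $y$ lifts to edges from $(x,k)$ to $(y,kc(e))$, with the same label as $e$. The group $K$ acts on the cover by label preserving deck transformations. We define
$$\Gamma_j=\langle\,S\mid\text{labels of closed paths in the covers of all bases}\,\rangle .$$
Let $X$ be the Cayley graph of $\Gamma_j$, with edges from $x$ to $xs$, and let $|x|=\dist(x,1)$. All relators have even length, so $X$ is bipartite.
\end{para}

\begin{para}\label{cells}
By Lemma \ref{data}(ii), two reduced paths with the same label, lying in covers of levels $t$ and $u$, either differ by a deck transformation or have length less than $\min(\ell_t,\ell_u)$. A cover of level $t$ has girth at least $100\ell_t$. So the disjoint union of the covers satisfies the graphical small cancellation condition $Gr'(1/100)$ of \cite[Definition 2.3]{GS}. By \cite[Lemma 2.15]{GS}, every label preserving map from a component of a cover to $X$ is an isometric embedding with convex image. We call such an image an \emph{embedded component}, and we call it a \emph{cell} if it contains a cycle.

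The first sentence of this paragraph shows that a cell $C$ has a well defined level $t$. Writing $\ell(C)=\ell_t$, it also shows that
\begin{equation}\label{overlap}
\text{if cells $C$ and $C'$ share a reduced path of length $\min(\ell(C),\ell(C'))$, then $C=C'$.}
\end{equation}
A cell of level $t$ has at most $n_t^2$ vertices. By convexity, a geodesic that meets a cell does so in a subpath.
\end{para}

\section{Preliminary lemmas on the Cayley graphs}

In this section $\Gamma$ is one of the groups $\Gamma_j$. Geodesics are parametrized by arc length, starting at $0$. We first record the form in which Strebel's classification of bigons will be used.

\begin{lemma}\label{ladder}
Let $\gamma$ and $\gamma'$ be distinct geodesics of length $m$ with the same endpoints and no other common vertex. Then there are cells $C_1,\dots,C_r$ and integers $0=s_0<\dots<s_r=m$ and $0=s_0'<\dots<s_r'=m$ such that, for every $i$, the paths $\gamma[s_{i-1},s_i]$ and $\gamma'[s'_{i-1},s'_i]$ lie in $C_i$ and have length at least $48\ell(C_i)$, and $|s_i-s_i'|<\ell(C_i)$.
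\end{lemma}

\begin{proof}
By \cite[Lemma 2.4]{GS}, the bigon bounds a disk diagram in which each face is bounded by a simple closed path of a cover and each interior arc is a piece. So the boundary of a face maps into a cell $C$ and has length at least $100\ell(C)$, and its interior arcs are shorter than $\ell(C)$. An exterior arc contained in $\gamma$ or in $\gamma'$ is at most half of the boundary of its face. The diagram is therefore a $(3,7)$-bigon, and by Strebel's theorem \cite[Theorem 2.12]{GS} it is a single face or a row of faces in which consecutive faces are separated by one arc running from $\gamma$ to $\gamma'$.

This gives the cells and the subdivisions, and the bound on $|s_i-s_i'|$ follows from the triangle inequality. Let $a$ and $a'$ be the lengths of the two geodesic sides of the $i$th face. Then $a+a'\ge98\ell(C_i)$ and $|a-a'|\le2\ell(C_i)$, so both are at least $48\ell(C_i)$.
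\end{proof}

\begin{para}\label{moves}
For each $x\ne1$ choose an edge leading from $x$ to a vertex closer to $1$. Following these edges gives a geodesic $\gamma_x$ from $x$ to $1$. Two of these geodesics stay together once they meet. The \emph{deep part} of a cell $C$ is
$$D(C)=\{x\mid |x|\ge40\ell(C)\text{ and }\gamma_x[0,40\ell(C)]\subseteq C\}.$$
Let $D_{>N}$ be the union of the deep parts of all cells of level greater than $N$.

If $x$ and $y$ are adjacent, we may name them so that $|x|=|y|+1$. Let $\gamma'$ be the edge $xy$ followed by $\gamma_y$. Then $\gamma_y$ and $\gamma'$ differ by adding or removing an initial edge, which we call a \emph{shift}. The geodesics $\gamma'$ and $\gamma_x$ are either equal, or begin with a bigon as in Lemma \ref{ladder} and coincide afterwards. We call the passage from either one to the other a \emph{switch}.
\end{para}

\begin{lemma}\label{separation}
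If $x\in D(C)$, $y\in D(C')$ and $4^{\dist(x,y)}\le\min(\ell(C),\ell(C'))$, then $C=C'$.
\end{lemma}

\begin{proof}
Let $\ell=\ell(C)$. Say that a geodesic $\gamma$ \emph{$a$-follows} $C$ if $\gamma[a,40\ell-a]$ is defined and lies in $C$. We claim that if $1\le a\le\ell$, a shift or a switch turns such a geodesic into one that $2a$-follows $C$. This is clear for a shift.

For a switch from $\gamma$ to $\gamma'$, use the notation of Lemma \ref{ladder}. There is nothing to prove if $s_r\le3a/2$. Otherwise choose $i$ with $s_{i-1}\le3a/2<s_i$, and consider the intersection of $[s_{i-1},s_i]$ with $[a,40\ell-a]$. If $s_i\ge40\ell-a$, it has length at least $37\ell$. If not, its length is at least $\min(s_i-s_{i-1},s_i/3)\ge16\ell(C_i)$. In both cases $C_i=C$, by \eqref{overlap}. Since $s'_{i-1}\le(1+\frac1{48})s_{i-1}\le2a$ and $s_i'\ge48\ell$, the claim is proved.

Now $\gamma_x$ $1$-follows $C$, so $\gamma_y$ $4^{\dist(x,y)}$-follows $C$. With $m=\min(\ell(C),\ell(C'))$, the path $\gamma_y[m,2m]$ lies in both cells, and \eqref{overlap} applies.
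\end{proof}

Call a set $Y\subseteq\Gamma$ \emph{$(\eps,L)$-amenable} if there are probability measures $h_x$, for $x\in\Gamma$, with $h_x$ supported in the ball of radius $L$ about $x$, such that $\|h_x-h_y\|_1\le\eps$ whenever $x\in Y$ and $y$ is adjacent to $x$.

The next lemma is our version of the averaged cut in \cite[Lemma 3.1]{Dy}. We divide $\gamma_x$ into syllables and choose one at random, with slowly varying weights.

\begin{lemma}\label{cut}
For every $\eps>0$ there is $R$ such that, for every $N$, the set $\{x\mid\dist(x,D_{>N})>R\}$ is $(\eps,L)$-amenable for some $L$.
\end{lemma}

\begin{proof}
Choose $t$ so that $\Delta=n_t^2$ exceeds $100/\eps$, and put $k=\Delta^4$ and $W=\Delta^6$. Call a cell \emph{small} if its level is at most $t$, and \emph{large} otherwise. By Lemmas \ref{data}(i) and \ref{separation}, the deep parts of distinct large cells are more than $3k$ apart.

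Let $\gamma$ be a geodesic from $x$ to $1$. Its \emph{syllables} are the small cells $C$ that meet $\gamma$ in a path of length at least $40\ell(C)$, together with the edges of $\gamma$ lying in no such cell. A syllable has diameter at most $\Delta$ and meets $\gamma$ in a subpath, whose initial parameter we call its \emph{entry time}. By \eqref{overlap}, distinct syllables have distinct entry times. Define a function $a_\gamma$ on the set consisting of all edges, all cells and the vertex $1$ by
\begin{align*}
a_\gamma(\Sigma)&=(k-\dist(x,\Sigma))_+&&\text{if $\Sigma$ is a syllable of $\gamma$,}\\
a_\gamma(C)&=W(k-\dist(x,D(C)))_+&&\text{if $C$ is a large cell,}\\
a_\gamma(1)&=W(k-|x|)_+,
\end{align*}
and by zero elsewhere. A syllable of nonzero weight has entry time less than $k+\Delta$. If $|x|\ge k/2$, then at least $k/(2\Delta)$ syllables are needed to cover the first $k/2$ edges, and each has weight at least $k/2$. If $|x|<k/2$, then $a_\gamma(1)\ge Wk/2$. In either case
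\begin{equation}\label{mass}
\|a_\gamma\|_1\ge\Delta^7/4.
\end{equation}

A shift changes the set of syllables by at most $2\Delta$ elements, since only the first syllable and its edges on $\gamma$ are affected. At most $2k$ of the remaining syllables change weight, each by at most $1$. The weights of the vertex $1$ and of at most one large cell change, each by at most $W$. So a shift changes $a_\gamma$ in norm by at most $2\Delta k+2k+2W\le6\Delta^6$.

Now let $\gamma$ and $\gamma'$ be, in either order, the two geodesics starting at $x$ in a switch from \ref{moves}. Their weights differ only on syllables that belong to just one of them. We count the syllables of $\gamma$, of nonzero weight, that are not syllables of $\gamma'$. In the notation of Lemma \ref{ladder}, put $u=s_{i-1}$ if $C_i$ is the first large cell of the bigon, and $u=s_r$ if there is none.

The cells of the bigon preceding time $u$ are syllables of both geodesics, and they cover $\gamma[0,u]$. There is no other syllable $\Sigma$ of $\gamma$ with entry time at most $u-\Delta$. Indeed, $\Sigma$ would be a cell, and by \eqref{overlap} it would contain none of the corresponding sides $\gamma[s_{l-1},s_l]$. So $\gamma\cap\Sigma$ would be covered by two of these sides and would have length less than $2\ell(\Sigma)$.

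If the bigon has no large cell, then the geodesics agree after time $u$, and syllables of $\gamma$ with entry time greater than $u+\Delta$ are syllables of $\gamma'$. Our count is then at most $2\Delta$. If $C_i$ is the first large cell, the count is at most $(k-u)_++2\Delta$. In this case $\gamma(u)\in D(C_i)$. For $u>0$ this holds because the rest of $\gamma$ is the chosen geodesic from $\gamma(u)$, and for $u=0$ because both geodesics begin with a side of $C_i$. Hence $(k-u)_+\le a_\gamma(C_i)/W$.

Write $a_x=a_{\gamma_x}$. Syllables have weight at most $k$. So for adjacent $x$ and $y$ with $|x|=|y|+1$, these estimates and \eqref{mass} give
$$\|a_x-a_y\|_1\le6\Delta^6+4\Delta k+\frac{2k}W\|a_x\|_1\le\frac{50}\Delta\|a_x\|_1 .$$
The normalizations of $a_x$ and $a_y$ thus differ by at most $100/\Delta<\eps$.

Choose a vertex in every edge and every cell. If $\dist(x,D_{>N})\ge k$, let $h_x$ be the image of $a_x/\|a_x\|_1$ under this choice. It is supported within distance $L=k+\max(n_t^2,n_N^2)$ of $x$. For all other $x$, let $h_x=\delta_x$. Then $R=k+1$ has the required property.
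\end{proof}

Inside a relator, amenability holds near every set that lies over a small part of the base.

\begin{lemma}\label{small}
For all $\eps>0$ and $R\in\N$ there are $\alpha>0$, $L$ and $t_0$ with the following property. Let $Z$ be a set of vertices of an embedded component of level $t\ge t_0$, lying over at most $\alpha n_t$ vertices of the base. Then the $R$-neighbourhood of $Z$ in $\Gamma$ is $(\eps,L)$-amenable.
\end{lemma}

\begin{proof}
Choose an integer $j\ge6(2R+3)/\eps$. Let $\alpha=\alpha_j(d+1)^{-2R-3}$, and choose $t_0$ with $100\ell_{t_0}\ge j+2$. Let $U$ be the $(2R+3)$-neighbourhood, in the base, of the image of $Z$. Then $|U|\le\alpha_jn_t$. Every nonempty $U'\subseteq U$ spans at most $(1+2/j)(|U'|-1)$ edges. This follows from the girth bound if $|U'|<j+2$, and from \eqref{sparse} otherwise.

By Edmonds' theorem \cite{Ed}, a nonnegative function on the edges of a finite graph is a convex combination of indicator functions of forests if its sum over the edges spanned by each nonempty vertex set $U'$ is at most $|U'|-1$. So there is a random forest on $U$ containing each edge spanned by $U$ with probability at least $1-2/j$.

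The preimage of this forest in the embedded component is a forest. Root each of its trees. For a vertex $v$ over $U$, take the uniform distribution on the first $j$ positions of the walk that goes from $v$ to the root and stays there. Let $m_v$ be the expectation of this measure. Then $\|m_v-m_w\|_1\le2/j+4/j$ for adjacent $v$ and $w$ over $U$.

If $\dist(x,Z)\le R+1$, choose a nearest point $z(x)\in Z$ and put $h_x=m_{z(x)}$. Otherwise put $h_x=\delta_x$. Suppose $\dist(x,Z)\le R$ and $y$ is adjacent to $x$. By convexity, $z(x)$ and $z(y)$ are joined by a path of length at most $2R+3$ in the component, and this path lies over $U$. Hence $\|h_x-h_y\|_1\le\eps$, and we may take $L=R+1+j$.
\end{proof}

\section{Local reflexivity of inductive limits and free products}

We write $\odot$ for the algebraic tensor product and $\otimes$ for the spatial one, and we abbreviate ``unital completely positive'' to u.c.p.

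\begin{para}\label{spatial}
Let $A$ and $B$ be unital C$^*$-algebras. A positive functional $\omega$ on $A\otimes B$ has a unique extension $\tilde\omega$ from $A\odot B$ to $A^{**}\odot B$ that is normal in the first variable. Call $\omega$ \emph{spatial} if $\tilde\omega$ is bounded for the spatial norm. By the theorem of Effros and Haagerup (\cite{EH}, \cite[\S9.2]{BO}), $A$ is locally reflexive if and only if every state on $A\otimes B$ is spatial, for every $B$. An element of $A^{**}\odot B$ involves only finitely many elements of $B$, so separable $B$ suffice.

Let $\pi\times\beta$ be a unital representation of $A\otimes B$, and let $\Pi$ be the resulting representation of $A^{**}\odot B$. Call a vector $\eta$ spatial if its vector functional is. This happens exactly when $x\mapsto\Pi(x)\eta$ is bounded for the spatial norm, and then $\|\Pi(x)\eta\|\le\|x\|\|\eta\|$. Hence \emph{the spatial vectors form a closed subspace, invariant under $\pi(A)$ and $\beta(B)$}. Since $\pi(A)''$ is a direct summand of $A^{**}$, all vectors are spatial if and only if
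\begin{equation}\label{minineq}
\Big\|\sum_lx_l\beta(b_l)\Big\|\le\Big\|\sum_lx_l\otimes b_l\Big\|\qquad(x_l\in\pi(A)'',\ b_l\in B).
\end{equation}
\end{para}

The maps in the next lemma are the generalized conditional expectations of Accardi and Cecchini \cite{AC}, and their convergence is a known martingale theorem \cite{HT}. We include a short proof.

\begin{lemma}\label{martingale}
Let $N$ be a von Neumann algebra with separable predual, generated by unital von Neumann subalgebras $N_1\subseteq N_2\subseteq\cdots$. Then there are u.c.p.\ maps $E_k:N\to N_k$ such that $E_k(x)\to x$ strongly for every $x\in N$.
\end{lemma}

\begin{proof}
Represent $N$ with a cyclic and separating vector $\xi$, and let $J$ be the modular conjugation. Let $e_k$ be the projection onto $\overline{N_k\xi}$, and let $J_k$ be the modular conjugation of $N_k$ on this subspace, extended by zero. For $x\in N$, the operator $e_kJxJe_k$ commutes with $N_ke_k$. So the formula $E_k(x)e_k=J_kJxJJ_k$ defines a u.c.p.\ map into $N_k$.

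Let $P$ and $Q$ be the real orthogonal projections onto $\overline{N_{sa}\xi}$ and $i\overline{N_{sa}\xi}$. By \cite{RvD}, $P-Q$ is injective and $J=\operatorname{sgn}(P-Q)$. In the same way $J_k=\operatorname{sgn}(P_k-Q_k)$, where $P_k$ and $Q_k$ are defined using $N_k$. Now $P_k\to P$ and $Q_k\to Q$ strongly, and the only discontinuity of $\operatorname{sgn}$ is not an eigenvalue of $P-Q$. Therefore $J_k\to J$ strongly, and $E_k(x)\xi=J_kJx\xi\to x\xi$. This suffices, because the sequence $E_k(x)$ is bounded and $\xi$ is separating.
\end{proof}

\begin{theorem}\label{limit}
The inductive limit of a sequence of separable locally reflexive C$^*$-algebras is locally reflexive.
\end{theorem}

\begin{proof}
After passing to quotients and adjoining a unit, we may assume that the limit $A$ is the closure of an increasing union of locally reflexive unital subalgebras $A_k$. Let $B$ be separable, and let $\pi\times\beta$ be the GNS representation of a state on $A\otimes B$. Apply Lemma \ref{martingale} to $N=\pi(A)''$ and $N_k=\pi(A_k)''$. For $x_l\in N$, inequality \eqref{minineq} for $A_k$ gives
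$$\Big\|\sum_lE_k(x_l)\beta(b_l)\Big\|\le\Big\|\sum_lE_k(x_l)\otimes b_l\Big\|\le\Big\|\sum_lx_l\otimes b_l\Big\|.$$
Letting $k\to\infty$ proves \eqref{minineq} for $A$.
\end{proof}

\begin{para}\label{facts}
Two simple facts will be used below.

(a) If $D$ is separable and locally reflexive and $E$ is a countably generated Hilbert $D$-module, then $\Kc(E)$ is locally reflexive. Indeed, each $M_n(D)$ is locally reflexive by \ref{spatial}, hence so is $D\otimes\Kc(\ell^2)$, and this algebra contains $\Kc(E)$ by Kasparov's stabilization theorem.

(b) If $C=C_0+I$, where the subalgebra $C_0$ and the ideal $I$ are locally reflexive, then $C$ is locally reflexive. Indeed, $C$ is a quotient of the split extension $\{(c_0,c)\in C_0\oplus C\mid c-c_0\in I\}$.
\end{para}

The next lemma is the counterpart of \cite[Lemma 2.1]{Dy}. Point-norm approximations of the identity need not converge on the bidual, so the proof given there does not apply. Instead we dilate the maps to an inductive system, an idea that goes back to Kirchberg \cite{K1}.

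\begin{lemma}\label{factor}
Let $A$ be a separable unital C$^*$-algebra. Suppose there are separable unital locally reflexive C$^*$-algebras $D_k$ and u.c.p.\ maps $\Phi_k:A\to D_k$ and $\Psi_k:D_k\to A$ such that $\Psi_k\Phi_k\to\id_A$ pointwise in norm. Then $A$ is locally reflexive.
\end{lemma}

\begin{proof}
Put $U_k=\Psi_k\Phi_k$ and let $(a_l)$ be dense in $A$. Passing to a subsequence, we may assume that $U_m$ moves each of the elements $a_l$ and $U_{m-1}\cdots U_k(a_l)$, for $l\le m$ and $k<m$, by less than $2^{-m}$. Then the pointwise limits $V_k=\lim_mU_m\cdots U_k$ exist, $V_k=V_{k+1}U_k$, and $V_k\to\id_A$ pointwise.

We construct separable locally reflexive algebras $C_1\subseteq C_2\subseteq\cdots$ with a common unit, u.c.p.\ maps $\kappa_k:C_k\to D_k$ and $*$-homomorphisms $\iota_k:D_k\to C_k$ such that
$$\kappa_k\iota_k=\id,\qquad\kappa_{k+1}|_{C_k}=\Phi_{k+1}\Psi_k\kappa_k.$$
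Start with $C_1=D_1$ and the identity maps. Given $C_k$, the Stinespring construction provides a countably generated Hilbert $D_{k+1}$-module $E$, a unital representation $\pi:C_k\to\Lc(E)$ and a vector $\xi\in E$ with $\langle\xi,\pi(c)\xi\rangle=\Phi_{k+1}\Psi_k\kappa_k(c)$. Let
$$C_{k+1}=\{(c,T)\in C_k\oplus\Lc(E)\mid T-\pi(c)\in\Kc(E)\},$$
and embed $C_k$ by $c\mapsto(c,\pi(c))$. This algebra is locally reflexive by \ref{facts}. Put $\kappa_{k+1}(c,T)=\langle\xi,T\xi\rangle$ and $\iota_{k+1}(y)=(0,\theta_{\xi y,\xi})$, where $\theta_{\xi y,\xi}$ is the operator $\zeta\mapsto\xi y\langle\xi,\zeta\rangle$.

The inductive limit $C$ of the $C_k$ is locally reflexive by Theorem \ref{limit}. The maps $V_{k+1}\Psi_k\kappa_k$ are compatible, so they define a u.c.p.\ map $\Lambda:C\to A$, and $\Lambda\iota_k\Phi_k=V_k$. Take a point-weak$^*$ cluster point of the maps $\iota_k\Phi_k:A\to C^{**}$, and let $\sigma:A^{**}\to C^{**}$ be its normal extension. This is a completely positive contraction. The normal map $\Lambda^{**}\sigma$ is the identity on $A$, hence on $A^{**}$.

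If $\omega$ is a state on $A\otimes B$, then $\omega'=\omega\circ(\Lambda\otimes\id)$ is spatial and $\tilde\omega=\tilde\omega'\circ(\sigma\otimes\id)$. So $\omega$ is spatial.
\end{proof}

For free products it is convenient to average over word length inside a Toeplitz--Pimsner algebra, following Dykema and Shlyakhtenko \cite{DS}. The approximating maps then take their values in the algebra itself.

\begin{theorem}\label{free}
Let $A_1$ and $A_2$ be separable unital locally reflexive C$^*$-algebras, with conditional expectations onto a common unital subalgebra whose GNS representations are faithful. Then their reduced amalgamated free product is locally reflexive.
\end{theorem}

\begin{proof}
The free product is a quotient of a C$^*$-subalgebra of the Toeplitz--Pimsner algebra $\mathcal T$ of a countably generated correspondence $E$ over $D=A_1\oplus A_2$; see \cite[\S5]{DS} or \cite[Theorem 4.8.2]{BO}. So it suffices to treat $\mathcal T$.

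Let $(\gamma_z)_{|z|=1}$ be the gauge action. Its fixed point algebra $\mathcal T_0$ is the closure of the increasing union of algebras $B_n$, where $B_0=D$ and $B_n=B_{n-1}+I_n$ for an ideal $I_n\cong\Kc(E^{\otimes n})$ of $B_n$ \cite[\S4.6]{BO}. By \ref{facts} and Theorem \ref{limit}, $\mathcal T_0$ is locally reflexive. Let
$$D_k=\{[x_{ij}]\in M_k(\mathcal T)\mid\gamma_z(x_{ij})=z^{i-j}x_{ij}\text{ for all }z\}.$$
For each diagonal matrix unit $e_{ii}$ we have $e_{ii}D_ke_{ii}\cong\mathcal T_0$, and the ideal generated by $e_{ii}$ is isomorphic to $\Kc(D_ke_{ii})$. These $k$ ideals have sum $D_k$, so $D_k$ is locally reflexive by \ref{facts}. Define u.c.p.\ maps $\Phi_k:\mathcal T\to D_k$ and $\Psi_k:D_k\to\mathcal T$ by
$$\Phi_k(x)=\int[z^{j-i}\gamma_z(x)]_{i,j}\,dz,\qquad\Psi_k([x_{ij}])=\frac1k\sum_{i,j}x_{ij},$$
where $dz$ is normalized Haar measure. Then $\Psi_k\Phi_k(x)$ is a Fej\'er mean of $x$, and it converges to $x$ in norm. Lemma \ref{factor} completes the proof.
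\end{proof}

\begin{corollary}
If $A$ is separable and locally reflexive and $D$ is separable and exact, then $A\otimes D$ is locally reflexive.
\end{corollary}

\begin{proof}
We may assume that $A$ is unital. By \cite{KP}, $D$ embeds in the nuclear algebra $\mathcal O_2$. The identity of $A\otimes\mathcal O_2$ approximately factors, by u.c.p.\ maps, through the algebras $M_n(A)$, so Lemma \ref{factor} applies.
\end{proof}

\section{Local reflexivity of the three group C$^*$-algebras}

Let $\Gamma$ be one of the groups $\Gamma_j$. We realize $A=C^*_r(\Gamma)$ by the right regular representation $(\rho(g)\xi)(x)=\xi(xg)$, and we put $M=A''$. Fix a separable unital C$^*$-algebra $B\subseteq\Lc(H)$, with $H$ separable and infinite dimensional. For each $g\in\Gamma$ fix a geodesic word $w_g$ representing $g$.

Let $\Uc$ be a free ultrafilter on $\N$, and let $\Hc$ be the corresponding ultrapower of the Hilbert space $\ell^2(\N\times\Gamma;H)$. We call the copies $\{s\}\times\Gamma$ \emph{sheets}. The algebra $A\otimes B$ acts on every sheet, which gives a representation $\pi\times\beta$ on $\Hc$. Every state on $A\otimes B$ is the weak$^*$ limit of a sequence of convex combinations of vector states from $\ell^2(\Gamma;H)$. It is therefore a vector state from $\Hc$, and our task is to show that all vectors in $\Hc$ are spatial.

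The algebra $\Dc=\ell^\infty(\N\times\N\times\Gamma)$ acts on $\Hc$ by multiplication, the first coordinate being the index of the sequence. It commutes with $\beta(B)$ and is normalized by the unitaries $u_g=\pi(\rho(g))$. A subset $Y$ of $\N\times\N\times\Gamma$ has slices $Y_{i,s}\subseteq\Gamma$.

We begin with two sufficient conditions for being spatial. The first is the usual passage from amenability to injectivity.

\begin{lemma}\label{injective}
Let $\Hc_0\subseteq\Hc$ be a closed subspace invariant under $\Dc$, $\pi(A)$ and $\beta(B)$. Suppose that for every $\eps>0$ and every finite set $\mathcal F\subseteq\Hc_0$ there are a number $L$ and a set $Y$, all of whose slices are $(\eps,L)$-amenable, such that $\|\zeta-1_Y\zeta\|\le\eps$ for $\zeta\in\mathcal F$. Then every vector in $\Hc_0$ is spatial.
\end{lemma}

\begin{proof}
We work on $\Hc_0$. Let $N$ be the von Neumann algebra generated by $\Dc$ and $\pi(A)$. Given $\eps$ and $\mathcal F$, take measures $h^{i,s}_x$ witnessing the amenability of the slices, and define $f_g\in\Dc$ by $f_g(i,s,x)=h^{i,s}_x(xg)$. Then $f_g=0$ for $|g|>L$, and $\sum_gf_g=1$. For $a\in S$, the function
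$$\delta_a=\sum_g|u_af_gu_a^*-f_{ag}|$$
has the value $\|h^{i,s}_{xa}-h^{i,s}_x\|_1$ at $(i,s,x)$. So $\delta_a\le\eps+2(1-1_Y)$.

The formula $\Phi(T)=\sum_gf_gu_gTu_g^*$ defines a u.c.p.\ map from $\Dc'$ to itself that fixes $N'$. If $T\in\Dc'$ is a self-adjoint contraction, then $u_a\Phi(T)u_a^*-\Phi(T)$ lies between $-\delta_a$ and $\delta_a$. A point-ultraweak cluster point of these maps, as $\eps$ decreases to $0$ and $\mathcal F$ increases, is thus a conditional expectation from $\Dc'$ onto $N'$.

The commutant of an abelian algebra is injective. So $N'$ is injective and hence semidiscrete, and multiplication on $N\odot N'$ is contractive for the spatial norm \cite[\S\S3.8, 9.3]{BO}. Since $\pi(A)''\subseteq N$ and $\beta(B)\subseteq N'$, this gives \eqref{minineq}.
\end{proof}

For a normal positive functional $\psi$ on $\Lc(\ell^2(\Gamma;H))$, put
$$|\psi|_2=\Big(\sum_{g\in\Gamma}|\psi(\rho(g)\otimes1)|^2\Big)^{1/2}.$$
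This quantity is subadditive and dominates $\|\psi\|$.

\begin{lemma}\label{normal}
If $\psi_i$ are normal positive functionals with $\sup_i|\psi_i|_2<\infty$, then the restriction of $\psi=\lim_\Uc\psi_i$ to $A\otimes B$ is spatial.
\end{lemma}

\begin{proof}
Let $c$ be the supremum. The inequality $|\psi_i(a\otimes1)|\le c\|a\delta_1\|$ holds for $a$ in the group algebra, and hence for $a\in M$ by Kaplansky's density theorem. It passes to $\psi$, so $\psi(\,\cdot\otimes1)$ is normal on $M$. For $b\ge0$, the functional $\psi(\,\cdot\otimes b)$ is dominated by a multiple of this one, and is normal too. The extension in \ref{spatial} is therefore the composition of the quotient map $A^{**}\odot B\to M\odot B$ with $\psi$. This is bounded for the spatial norm.
\end{proof}

\begin{para}\label{lift}
Let $(\Theta,K,c)$ be a base with vertex set $V$, let $\chi$ be a character of $K$, and let $f:V\to H$. Define a function on the cover by $f^\chi(x,k)=|K|^{-1/2}\chi(k)f(x)$. Embed each component of the cover in $X$. The restrictions of $f^\chi$ to the components become vectors in $\ell^2(\Gamma;H)$, and we let $\psi_{\chi,f}$ be the sum of their vector functionals. By convexity, $x$ and $xg$ both lie in an embedded component exactly when $w_g$ labels a path from $x$ inside it. Consequently,
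\begin{equation}\label{coeff}
\psi_{\chi,f}(\rho(g)\otimes b)=\langle(T_{w_g}^{\chi\circ c}\otimes b)f,f\rangle .
\end{equation}

Conversely, let $\eta\in\ell^2(\Gamma;H)$ be supported in a cell. Regard it as a function on the corresponding cover, vanishing on the other components. Its Fourier expansion is $\eta=\sum_\chi(f_\chi)^\chi$, with $\sum_\chi\|f_\chi\|^2=\|\eta\|^2$. This expansion identifies the unsigned operator $T_w$ of the cover with $\bigoplus_\chi T_w^{\chi\circ c}$. So the vector functional of $\eta$ agrees on $A\otimes B$ with $\sum_\chi\psi_{\chi,f_\chi}$.
\end{para}

A large deck group can make $|\psi_{\chi,f}|_2$ large even when $f$ is flat. However, the part of $f$ responsible for this has small rank, and so it can be imitated on $\Theta_t'$, whose deck group has order two.

\begin{lemma}\label{rank}
In the situation of \ref{lift}, suppose that the base has level $t$ and that $f$ is flat. Then there are a decomposition $f=f'+f''$ into flat functions and a normal positive functional $\varphi$ such that $|\psi_{\chi,f'}|_2\le2$, $|\varphi|_2\le2$, and
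$$|(\psi_{\chi,f''}-\varphi)(\rho(g)\otimes b)|\le\|b\|/t\qquad(|g|\le t,\ b\in B).$$
\end{lemma}

\begin{proof}
Let $\varrho_f=\sum_x\langle\,\cdot\,,f(x)\rangle f(x)$, a positive operator on $H$ of trace at most $1$. We first show that
\begin{equation}\label{energy}
|\psi_{\chi,f}|_2^2\le2+|K|\,\|\varrho_f\|.
\end{equation}
By \eqref{coeff}, the left side is at most
$$\sum_g\sum_{x,x'}|\langle f(xw_g),f(x)\rangle|\,|\langle f(x'w_g),f(x')\rangle|,$$
where $x$ and $x'$ range over the vertices at which a path labelled $w_g$ starts. By Lemma \ref{data}(iii), there are at most $2n_t^2$ terms with $x\ne x'$, including those with $g=1$. Each of them is at most $n_t^{-2}$. Given $x$ and $y$, at most $|K|$ elements $g$ satisfy $xw_g=y$, because $g$ is determined by the endpoint of the lift of the path starting at $(x,1)$. So the terms with $x=x'$ contribute at most
$$|K|\sum_{x,y}|\langle f(y),f(x)\rangle|^2=|K|\operatorname{Tr}(\varrho_f^2)\le|K|\,\|\varrho_f\|.$$
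This proves \eqref{energy}. For the base $\Theta_t'$ we have $|K|=2$, and we may take $f'=f$, $f''=0$ and $\varphi=0$.

For the base $\Theta_t$, let $r=|K_t|$ and let $P$ be the spectral projection of $\varrho_f$ for $(1/r,\infty)$. Its rank is at most $r$. Put $f'=(1-P)f$ and $f''=Pf$. Both are flat, and $|\psi_{\chi,f'}|_2\le2$ by \eqref{energy}. Identify $\Cx^r$ with a subspace of $H$ containing $PH$.

Regard $\chi$ as a character of $K_t^3$ through the $j$th coordinate, and let $\sigma$ be the signing of $\Theta'_t$ in Lemma \ref{data}(vi). It is $\chi'\circ\sigma_t'$ for a character $\chi'$ of $\{\pm1\}$. For $b\in\mathcal B(t,r)$ and a flat $\Cx^r$-valued function $v$ on $\Theta_t'$, put
$$\Lambda(b)=\sum_w\langle(T_w^{\chi\circ c}\otimes b_w)f'',f''\rangle,\qquad\Lambda_v(b)=\sum_w\langle(T_w^{\sigma}\otimes b_w)v,v\rangle .$$
By Lemma \ref{data}(vi), for every $b$ there is $v$ with $\operatorname{Re}(\Lambda-\Lambda_v)(b)\le1/t$. The minimax theorem gives a single convex combination with
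$$\operatorname{Re}\Big(\Lambda-\sum_l\lambda_l\Lambda_{v_l}\Big)(b)\le1/t\qquad\text{for all }b\in\mathcal B(t,r).$$
Multiplying $b$ by scalars of modulus one, we may replace the real part by the absolute value. Let $\varphi=\sum_l\lambda_l\psi_{\chi',v_l}$. Then $|\varphi|_2\le2$ by \eqref{energy}. The last assertion follows from \eqref{coeff}, on taking a family whose only nonzero entry, at $w_g$, is the compression to $\Cx^r$ of a contraction in $B$.
\end{proof}

\begin{theorem}\label{factors}
Each of $C^*_r(\Gamma_1)$, $C^*_r(\Gamma_2)$ and $C^*_r(\Gamma_3)$ is locally reflexive.
\end{theorem}

\begin{proof}
Let $Q_N\in\Dc$ be the indicator function of $\N\times\N\times D_{>N}$, and let $Q$ be the strong limit on $\Hc$ of these decreasing projections. Let $\Hc_0$ be the orthogonal complement of $\bigcup_gu_gQ\Hc$. It is invariant under $\Dc$, $\pi(A)$ and $\beta(B)$. For $\zeta\in\Hc_0$ and fixed $R$, the part of $\zeta$ within distance $R$ of $D_{>N}$ has squared norm at most $\sum_{|g|\le R}\|Q_Nu_g\zeta\|^2$, which tends to $0$ as $N\to\infty$. By Lemmas \ref{cut} and \ref{injective}, all vectors in $\Hc_0$ are spatial. In view of \ref{spatial}, it remains to treat the functional $\omega$ of a vector $\zeta\in Q\Hc$.

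Represent $\zeta$ by a bounded sequence $(\zeta_i)$. Let $N_i$ be the largest $N\le i$ such that the part of $\zeta_i$ outside $\N\times D_{>N}$ has norm at most $1/N$, and let $N_i=0$ if there is none. Then $N_i\to\infty$ along $\Uc$, and we may assume that $\zeta_i$ is supported in $\N\times D_{>N_i}$. Split $\zeta_i$ according to sheets and deep parts. By Lemma \ref{separation}, for each $g$ the cross terms in $\langle(\rho(g)\otimes b)\zeta_i,\zeta_i\rangle$ vanish once $N_i$ is large. So \ref{lift} gives
\begin{equation}\label{mixture}
\omega=\lim_\Uc\sum_s\psi_{\chi_{i,s},f_{i,s}}\quad\text{on }A\otimes B,\qquad\sup_i\sum_s\|f_{i,s}\|^2<\infty .
\end{equation}
Here $s$ runs through a countable set, and $f_{i,s}$ is a nonzero function on a base of level $t(i,s)>N_i$.

Keep these bases and characters fixed. For each $i$, assign a separate sheet to every pair consisting of an index $s$ and a component of the corresponding cover. The construction in \ref{lift} then associates to every family $v=(v_{i,s})$ with $\sup_i\sum_s\|v_{i,s}\|^2<\infty$ a vector $\eta(v)\in\Hc$. This vector depends linearly on $v$, and its functional is given by \eqref{mixture} with $v$ in place of $f$. We must show that $\eta(f)$ is spatial.

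For $m\in\N$, consider the vertices $x$ of the base of $f_{i,s}$ at which
$$\|f_{i,s}(x)\|^2>m\|f_{i,s}\|^2/n_{t(i,s)}.$$
There are at most $n_{t(i,s)}/m$ of them. Let $Z^m\subseteq\N\times\N\times\Gamma$ consist of their lifts to the embedded components, on the assigned sheets. The sets $Z^m$ decrease, so $1_{Z^m}\eta(f)$ converges in norm to a vector $\eta_0$, and $\eta_0$ is supported in every $Z^m$.

Let $\Hc_1$ be the smallest closed subspace containing $\eta_0$ that is invariant under $\Dc$, $\pi(A)$ and $\beta(B)$. Given $\eps$ and a finite set $\mathcal F\subseteq\Hc_1$, there is $R$ such that each element of $\mathcal F$ is within $\eps$ of a vector supported in the sheetwise $R$-neighbourhood of every $Z^m$. Take $\alpha$, $L$ and $t_0$ from Lemma \ref{small}, and take $m\ge1/\alpha$. Let $Y$ be the $R$-neighbourhood of $Z^m$, with its slices replaced by the empty set on the $\Uc$-null set of indices $i$ where $N_i<t_0$. Then $Y$ satisfies the hypothesis of Lemma \ref{injective}. Hence $\eta_0$ is spatial.

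It now suffices to show that $(1-1_{Z^m})\eta(f)$ is spatial for every $m$. This vector is $\eta((\lambda_{i,s}^{1/2}v_{i,s}))$, where $\lambda_{i,s}=m\|f_{i,s}\|^2$ and each $v_{i,s}$ is flat. Lemma \ref{rank} gives decompositions $v_{i,s}=v'_{i,s}+v''_{i,s}$ and functionals $\varphi_{i,s}$. So our vector is the sum of two vectors, whose functionals on $A\otimes B$ are
$$\lim_\Uc\sum_s\lambda_{i,s}\psi_{\chi_{i,s},v'_{i,s}}\qquad\text{and}\qquad\lim_\Uc\sum_s\lambda_{i,s}\psi_{\chi_{i,s},v''_{i,s}}=\lim_\Uc\sum_s\lambda_{i,s}\varphi_{i,s}.$$
The equality holds because $t(i,s)>N_i$, $N_i\to\infty$ along $\Uc$, and $\sup_i\sum_s\lambda_{i,s}<\infty$. Both functionals are spatial by Lemma \ref{normal}.
\end{proof}

\section{Failure of local reflexivity for tensor products}

\begin{theorem}\label{tensor}
The C$^*$-algebra $C^*_r(\Gamma_1)\otimes C^*_r(\Gamma_2)\otimes C^*_r(\Gamma_3)$ is not locally reflexive. Hence the class of locally reflexive C$^*$-algebras is not closed under spatial tensor products.
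\end{theorem}

\begin{proof}
The algebra is $A=C^*_r(G)$, where $G=\Gamma_1\times\Gamma_2\times\Gamma_3$. Let $\rho$ be the right regular representation of $G$, let $M=A''$, and let $\tau$ be the canonical trace. For a word $w$, let $\bar w=(w,w,w)\in G$.

By Lemma \ref{data}(iv), $\Theta_t$ has a component $\Xi_t$ of average degree at least $0.95d$. For a vertex $x$ of $\Xi_t$, the map $c_t$ induces a homomorphism $\pi_1(\Xi_t,x)\to K_t^3$. It is onto. Otherwise a nontrivial character $\chi$ would be trivial on its image. The adjacency operator of $\Xi_t$ with signing $\chi\circ c_t$ would then be conjugate to the unsigned one, whose norm is at least $0.95d$. This contradicts Lemma \ref{data}(v).

The components of the covers embed in the Cayley graphs. So the label $w$ of a closed path at $x$ satisfies $\bar w=1$ exactly when the path has trivial image in $K_t^3$. Therefore
$$H_x=\{\bar w\mid w\text{ labels a closed path at }x\}$$
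is a subgroup of $G$ of order $|K_t|^3=n_t^{6/5}$. Each nontrivial element of $H_x$ has a coordinate of length at least $100\ell_t$, because distinct vertices in one fibre of a cover are at least that far apart. Let $p_x=|H_x|^{-1}\sum_{h\in H_x}\rho(h)$ and $q_t=\bigvee_{x\in\Xi_t}p_x\in M$. Then
\begin{equation}\label{trace}
\tau(q_t)\le n_t\cdot n_t^{-6/5}=n_t^{-1/5}.
\end{equation}

Let $T_{s,t}$ be the unsigned operator of \ref{labelled} for the letter $s$ and the graph $\Xi_t$, and put
$$Y_t=\sum_{s\in S^{\pm1}}\rho(\bar s)\otimes T_{s,t}.$$
This is the adjacency operator of the graph on $G\times\Xi_t$ that joins $(g,x)$ to $(g\bar s,xs)$. In particular, $\|Y_t\|\le d$. By the previous paragraph, every component of this graph is a copy of the $K_t^3$-cover of $\Xi_t$ defined by $c_t$, and the component of $(g,x)$ has fibre $gH_x$ over $x$. On each component, $Y_t$ is the direct sum of the adjacency operators of $\Xi_t$ with the signings $\chi\circ c_t$. The summands for the trivial character together form the range of the projection $\sum_xp_x\otimes e_{xx}$, which lies under $q_t\otimes1$. So Lemma \ref{data}(v) gives
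\begin{equation}\label{gap}
\|Y_t((1-q_t)\otimes1)\|\le7d/8.
\end{equation}

By \eqref{trace} and the growth of $n_t$, there is $t_0$ such that $p=1-\bigvee_{t\ge t_0}q_t$ satisfies $\tau(1-p)\le10^{-4}$. Let $B$ be the unital C$^*$-algebra generated by the operators $T_s=\bigoplus_{t\ge t_0}T_{s,t}$, and let $Y=\sum_s\rho(\bar s)\otimes T_s\in A\odot B$. Then $\|Y\|\le d$, and by \eqref{gap} the element $(p\otimes1)Y(p\otimes1)$ of $M\odot B$ has spatial norm at most $7d/8$.

For $t\ge t_0$, let $\omega_t$ be the state on $A\otimes B$ given by the normalized indicator function of one component of $G\times\Xi_t$. Then $\omega_t(Y)$ is the average degree of $\Xi_t$. Also, $\omega_t(\rho(g)\otimes1)$ is the proportion of vertices $x$ with $g\in H_x$, and for fixed $g\ne1$ this is eventually zero. So a weak$^*$ cluster point $\omega$ of the $\omega_t$ satisfies
$$\omega(Y)\ge0.95d,\qquad\omega(\,\cdot\otimes1)=\tau.$$

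Let $(\pi\times\beta,\xi)$ be the GNS representation of $\omega$. The functional on $A$ given by a vector $\beta(b)\xi$ is dominated by $\|b\|^2\tau$, and these vectors form a cyclic set for $\pi(A)$. Hence $\pi$ extends to a normal representation of $M$, with range $\pi(A)''$. We have $\|\xi-\pi(p)\xi\|=\tau(1-p)^{1/2}\le10^{-2}$. If $A$ were locally reflexive, \eqref{minineq} would give
$$\tfrac78d\ \ge\ \big\langle(\pi\times\beta)(Y)\pi(p)\xi,\pi(p)\xi\big\rangle\ \ge\ \omega(Y)-2d\cdot10^{-2}\ \ge\ 0.93d,$$
which is false. The last assertion of the theorem now follows from Theorem \ref{factors}.
\end{proof}

The free product theorem allows the three groups to be merged into one.

\begin{corollary}\label{square}
There is a finitely generated group $G$ such that $C^*_r(G)$ is simple, has a unique tracial state and is locally reflexive, while $C^*_r(G)\otimes C^*_r(G)=C^*_r(G\times G)$ is not locally reflexive.
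\end{corollary}

\begin{proof}
Let $\Lambda=\Gamma_1*\Gamma_2*\Gamma_3$. By Theorems \ref{factors} and \ref{free}, $C^*_r(\Lambda)$ is locally reflexive. By Theorem \ref{tensor}, $C^*_r(\Lambda^4)$ is not, since local reflexivity passes to subalgebras. So one of $\Lambda$ and $\Lambda^2$ is a group $G_0$ for which $C^*_r(G_0)$ is locally reflexive and $C^*_r(G_0\times G_0)$ is not. By Theorem \ref{free} again, $G=G_0*\Z$ has the same two properties. Its reduced C$^*$-algebra is simple and has a unique tracial state by \cite{PS}.
\end{proof}

\end{document}
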